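\documentclass[11pt,fleqn]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QED}{{\hfill{} $\Box$}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Index}{\operatorname{Index}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sw}{\mathsf{w}}

\newtheorem{definition}{Definition}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

\title{The Index of Hypoelliptic Operators Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\begin{center}{\bf Abstract}\end{center}
We show that the general index problem for hypoelliptic differential operators has no algorithmic solution, and we find the loss of derivatives at which it becomes unsolvable. Suppose that a system $P$ and its adjoint are subelliptic with loss of $\delta<1$ derivatives. Then the index depends only on the classical principal symbol. If $\delta<2/3$ we prove that $P$ is elliptic, so that the Atiyah-Singer formula computes the index. For $\delta=2/3$ we construct a linear pencil of such systems on the $7$-torus, of first order and with trigonometric polynomial coefficients, whose index solves the halting problem. With a larger loss, the index is uncomputable even for scalar operators on the $4$-torus.

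}

\section{Introduction}

In [vE1], [vE2], [vE3] van Erp computed the index of hypoelliptic operators on contact manifolds and on foliated manifolds. The introduction to [vE3] divides this kind of problem into two parts. One first shows that the operator determines a class in $K^0(T^*M)$ to which the Atiyah-Singer formula applies. One then has to calculate that class. Van Erp observes that the first part works in great generality, whereas the second has no general method.

Much has been achieved since. The contact case was completed by Baum and van Erp [BvE], and given a local formula by Gorokhovsky and van Erp [GvE]. Filtered manifolds were treated by Mohsen [Mo1] and by Goffeng and Kuzmin [GK]. Building on the calculus of [AMY], Mohsen [Mo2] proved an index theorem for all maximally hypoelliptic operators with maximally hypoelliptic adjoint. Like the earlier theorems of H\"ormander [H\"o2] and Boutet de Monvel [Bo], each of these results concerns the invertible elements of a particular symbolic calculus. Behind all of them lies one question: {\em can the index of a hypoelliptic operator be calculated from its coefficients}, as it can for an elliptic operator?

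We prove that it cannot. The failure occurs for operators that are as close to elliptic as a non-elliptic operator can be. Consider first order systems $P$ such that both $P$ and $P^*$ gain $\varepsilon>0$ derivatives in the Sobolev scale. For these the first part of van Erp's program presents no difficulty, and the index is a function of the ordinary principal symbol. We show that $\varepsilon>1/3$ forces $P$ to be elliptic, and that at $\varepsilon=1/3$ the index is an {\em uncomputable} function of the principal symbol. So no refinement of the symbolic calculus will give an effective index formula for this class.

The proof has three ingredients. The first is an index theorem. To an overdetermined system $A$ that is linear in creation and annihilation operators we attach a subelliptic operator whose index is a multiple of $\dim\Ker A$. The reduction to a Toeplitz operator on the kernel of a model operator goes back to Gru\v{s}in [Gr] and Boutet de Monvel, and it also underlies the examples in [vE2] and [Mo2]. What is new is that the model is an arbitrary system with closed range and finite dimensional kernel, and that the loss of derivatives does not depend on the model. The second ingredient is a system of this kind that runs a counter machine. The third is a parity argument, which shows that a self-adjoint linear system never has a spectral gap at zero. It is responsible for the threshold $1/3$.

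Undecidability is known for other questions in linear analysis. Examples are the existence of power series solutions [DL], the spectral gap of spin systems [CPW], and the existence of zero energy states in quantum theories [Ta], [CJMM]. Those results do not concern the index of operators on closed manifolds. The additional difficulty here is that every operator in our family must satisfy the subelliptic estimates, whether or not the machine halts. In particular the usual encoding of a Diophantine equation, whose solution set may be infinite, is of no use to us.

\section{The Index Problem for Subelliptic Operators}

Let $M$ be a closed manifold of dimension $n$, and let
\[ P\;\colon\; C^\infty(E^0)\to C^\infty(E^1)\]
be a differential operator of order $k\ge 1$, with formal adjoint $P^*$. It is {\em hypoelliptic} if every distribution $u$ is smooth on each open set where $Pu$ is smooth. If $P$ and $P^*$ are hypoelliptic their kernels are finite dimensional, and
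\[ \Index P=\dim\Ker P-\dim\Ker P^*.\]
We write $\|\cdot\|_s$ for the standard Sobolev norms, $\|\cdot\|$ for the $L^2$ norm, and $D=-i\partial$.

\begin{definition}
Let $0\le\delta<1$. We call $P$ {\em subelliptic with loss $\delta$} if the estimate
\begin{equation}\label{sub}
 \|u\|_{k-\delta}\le C(\|Pu\|+\|u\|_{k-1}),\qquad u\in C^\infty,
\end{equation}
holds both for $P$ and for $P^*$.
\end{definition}

To speak of algorithms we need operators that are described by finite data. A differential operator between trivial bundles on $\TT^n=(\RR/2\pi\ZZ)^n$ will be called {\em rational} if the entries of its coefficients are trigonometric polynomials with Fourier coefficients in $\mathbb{Q}(i)$. For an elliptic rational operator with symbol $\sigma$, the Atiyah-Singer formula [AS] gives the index as a constant times the integral of $\tr(\sigma^{-1}d\sigma)^{2n-1}$ over $\TT^n\times S^{n-1}$. This integer can be found by numerical integration.

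Recall that a set $S\subseteq\mathbb{N}$ is {\em recursively enumerable} if it is the set of inputs on which some program halts, and that for some such sets membership is undecidable. Here is the main result.

\begin{theorem}\label{thmMain}
Let $S\subseteq\mathbb{N}$ be recursively enumerable and let $n\ge 7$. There are rational first order operators $P_0,P_1$ on $\TT^n$ such that $P_1+mP_0$ is subelliptic with loss $2/3$ for every integer $m\ge 1$, and
\[ \Index(P_1+2^jP_0)=0\quad\Longleftrightarrow\quad j\in S.\]
Hence no algorithm computes the index of rational operators that are known to be subelliptic with loss $2/3$, or even decides whether it is zero.
\end{theorem}

The number $2/3$ cannot be lowered, whatever the manifold, the order or the size of the system.

\begin{theorem}\label{thmSharp}
A differential operator that is subelliptic with loss $\delta<2/3$ is elliptic.
\end{theorem}

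For scalar operators Theorem \ref{thmSharp} follows from the Egorov-H\"ormander characterization of subellipticity ([H\"o3], Chapter 27). That characterization does not cover general systems. Finally, if we ask only for hypoellipticity, one equation in four variables is enough.

\begin{theorem}\label{thmScalar}
Let $S\subseteq\mathbb{N}$ be recursively enumerable. There are rational scalar operators $P_0,P_1,P_2$ on $\TT^4$ such that $P_2+mP_1+m^2P_0$ and its adjoint are hypoelliptic for every integer $m\ge 1$. For $m=2^j$ the index is $0$ if $j\in S$, and $-2$ if $j\notin S$.
\end{theorem}

We make no claim that the dimensions $7$ and $4$ are the smallest possible. Theorem \ref{thmMain} is proved in Sections \ref{secFred}--\ref{secProof}, Theorem \ref{thmSharp} in Section \ref{secSharp}, and Theorem \ref{thmScalar} in Section \ref{secScalar}.

\section{Fredholm Theory with Loss of Derivatives}\label{secFred}

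The following facts are standard (see [H\"o1]), and we only recall the argument.

\begin{proposition}\label{propFred}
Let $P$ be subelliptic with loss $\delta$. Then $P$ is hypoelliptic, and
\[ \|u\|_{s+k-\delta}\le C_s(\|Pu\|_s+\|u\|_{s+k-1})\]
for all real $s$. The range of $P$ on $C^\infty$ is the orthogonal complement of $\Ker P^*$. Every operator with the same principal symbol as $P$ is subelliptic with the same loss and the same index.
\end{proposition}
{\bf Proof.}
Apply (\ref{sub}) to $\Lambda u$, where $\Lambda$ runs through a family of mollifiers with scalar symbols that is bounded in order $s$. The commutators $[P,\Lambda]$ are bounded in order $s+k-1$. This gives the estimate. It also shows that, locally, $u\in H^{s+k-1}$ and $Pu\in H^s$ imply $u\in H^{s+k-\delta}$, and hypoellipticity follows by iteration. The space $\{u\in H^{k-1}: Pu\in L^2\}$ embeds compactly in $H^{k-1}$. So $P$ is Fredholm from this space to $L^2$, with cokernel $\Ker P^*$. Lower order terms do not change the space, and are compact perturbations.

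\QED

\noindent{\bf Remark.}
If $k=1$, the operator $\left(\begin{smallmatrix}0&P^*\\P&0\end{smallmatrix}\right)$ is essentially self-adjoint, has compact resolvent, and has bounded commutators with $C^\infty(M)$. It defines a class in $K_0(M)\cong K^0(T^*M)$, and the Atiyah-Singer formula applied to this class gives the index of $P$. Theorem \ref{thmMain} says that this class cannot be computed.

\vskip 6pt
All our index calculations will be reduced to the index of the unilateral shift. For a Hilbert space $\mathcal H$ we decompose $L^2(\TT^1,\mathcal H)$ into Fourier modes $e^{i\tau\theta}\mathcal H$, $\tau\in\ZZ$.

\begin{proposition}\label{propShift}
Let $X_\tau\colon\CC^{r_\pm}\to\mathcal H$ and $Y_\tau\colon\mathcal H\to\CC^{r_\pm}$ be uniformly bounded, where $\pm$ is the sign of $\tau$ (say $+$ for $\tau=0$). Assume that, in norm as $|\tau|\to\infty$,
\[ Y_\tau X_\tau\to 1,\qquad X_{\tau+1}-X_\tau\to 0,\qquad Y_{\tau+1}-Y_\tau\to 0.\]
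Let $q=\limsup\|X_\tau Y_\tau\|$, and let $K_\tau$ be compact operators on $\mathcal H$ with
\[ \limsup\|K_\tau-X_\tau Y_\tau\|<(2+4q)^{-1}.\]
Put $K=\bigoplus K_\tau$. Then $1+(e^{i\theta}-1)K$ and $1+(e^{-i\theta}-1)K$ are Fredholm, and the first has index $r_--r_+$.
\end{proposition}
{\bf Proof.}
Let $X,Y$ be the direct sums, and $U=e^{\pm i\theta}$. In the Calkin algebra $XY$ is an idempotent of norm $q$ that commutes with $U$. So $1+(U-1)XY$ has the inverse $1+(U^{-1}-1)XY$ there, of norm at most $1+2q$. By the hypothesis on $K$, the operator $1+(U-1)K$ is Fredholm with the same index. This is also the index of $1+Y(U-1)X$. For $U=e^{i\theta}$ the latter is a compact perturbation of the direct sum of $r_+$ unilateral shifts and $r_-$ adjoints of the unilateral shift.

\QED

\section{The Index as the Dimension of a Kernel}\label{secIndex}

By a {\em linear system} on $\RR^d$ we mean an operator $A=A_+$, where
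\[ A_\pm=\sum_{j=1}^d(\pm\alpha_jy_j+\beta_j\partial_{y_j})\;\colon\;\mathcal S(\RR^d,\CC^p)\to\mathcal S(\RR^d,\CC^q).\]
Here $\alpha_j,\beta_j$ are constant matrices, which need not be square. We say that an operator $A$ on Schwartz functions {\em has a gap} if its kernel in $\mathcal S$ is finite dimensional and
\[ \dist(v,\Ker A)\le C_A\|Av\|,\qquad v\in\mathcal S,\]
where the distance is taken in $L^2$. No ellipticity is assumed.

We need one fixed auxiliary operator, the vortex Dirac operator of Jackiw and Rossi [JR]. For a complex function $\Phi$ of two real variables let
\[ B(\Phi)=\begin{pmatrix}0&G^*\\G&0\end{pmatrix},\qquad
G=\begin{pmatrix}\partial_1+i\partial_2&\Phi\\ \bar\Phi&\partial_1-i\partial_2\end{pmatrix},\]
acting on $\CC^4$-valued functions. On the plane with complex coordinate $z$ put $B_\pm=B(\pm z^2)$. The two signs are conjugate by a constant unitary matrix. The square of $B_\pm$ is $-\partial_1^2-\partial_2^2+|z|^4$ plus a matrix that is linear in $z,\bar z$. Therefore $B_\pm$ has compact resolvent, its kernel consists of Schwartz functions, and the projection $\Pi_B$ onto the kernel satisfies
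\begin{equation}\label{Bgap}
 \|(1+|z|^2)(1-\Pi_B)f\|\le C\|B_\pm f\|.
\end{equation}
The number $\nu=\dim\Ker B_\pm$ is not zero. Indeed, let $g$ be the decaying solution of Airy's equation $g''(s)=2sg(s)$. For $\Phi=z^2$ the operator $G$ annihilates $(-g'(|z|^2/2),\,\bar z\,g(|z|^2/2))$.

Now let $(x,w,\theta)$ be coordinates on $\TT^d\times\TT^2\times\TT^1$, and let $\Delta\ge 0$ be the Laplacian in $(x,w)$. Put
\[ W=\sum_{j=1}^2(2-2\cos w_j),\quad V=W^2+\sum_{j=1}^d(2-2\cos x_j),\quad \Phi=(\sin w_1+i\sin w_2)^2.\]
On functions $v=(v',v'')$ of $(x,w)$ with values in $(\CC^p\oplus\CC^q)\otimes\CC^4$ define
\[ \mathcal D_\tau=\begin{pmatrix}B(\tau\Phi)&A_\tau^*\\A_\tau&-B(\tau\Phi)\end{pmatrix},\qquad
A_\tau=\sum_{j=1}^d(\alpha_j\,\tau\sin x_j+\beta_j\partial_{x_j}),\]
and let $E(v',v'')=(v',0)$. Substituting $D_\theta$ for $\tau$ turns $\mathcal D_\tau$ into a first order operator $\mathcal D$ on $\TT^{d+3}$. The operator that interests us is
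\begin{equation}\label{defP}
 P=L+\kappa(e^{i\theta}-1)EWD_\theta^2,\qquad L=\Delta+(V+\kappa W)D_\theta^2+i\mathcal DD_\theta.
\end{equation}

\begin{theorem}\label{thmIndex}
There is a number $\kappa_0>0$, depending only on $d$, with the following property. Suppose that $0<\kappa\le\kappa_0$, that $\|\alpha_j\|,\|\beta_j\|\le\kappa^2$, and that $A_+$ and $A_-$ have a gap. Then the operator $P$ in (\ref{defP}) is subelliptic with loss $2/3$, and
\[ \Index P=\nu\,(\dim\Ker A_--\dim\Ker A_+).\]
\end{theorem}
It is essential that $\kappa_0$ does not depend on the gap constant $C_A$. The reason is that on the mode $\tau$ the system $A$ contributes to $P$ at order $|\tau|^{3/2}$, whereas $B$ and $W$ contribute at order $|\tau|^{4/3}$. Any gap, however small, eventually dominates.

\vskip 6pt
\noindent{\bf Proof.}
In Steps 1--3, constants $C$ depend only on $d$. The number $\kappa$ is small, and $|\tau|$ exceeds a bound that may depend on $\kappa$ and $A$. The subscript $\pm$ is the sign of $\tau$. Put $\lambda=|\tau|^{1/3}$ and
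\[ \sh=\lambda^{-4}(\Delta+\tau^2V),\qquad \sd=\lambda^{-1}\mathcal D_\tau,\qquad \sw=\lambda^2W.\]
On the mode $\tau$, both $L$ and $L^*$ have the form $\lambda^4\ell$, with
\[ \ell=\sh+\kappa\sw+i\epsilon\sd,\qquad \epsilon=1\text{ or }-1.\]
The sign $\epsilon$ will play no role. Since $B(\tau\Phi)$ commutes with $A_\tau$ and $A^*_\tau$,
\[ \|\mathcal D_\tau v\|^2=\|B(\tau\Phi)v\|^2+\|A_\tau v'\|^2+\|A_\tau^*v''\|^2.\]
We measure $v$ by the quantity $\Theta(v)=\|\sh v\|+\|\sd v\|+\kappa\|v\|$.

\vskip 4pt
{\em Step 1. A commutator estimate.}
Integration by parts gives ${\rm Re}\ang{\Delta v,Vv}\ge -C\|v\|^2$, and hence
\begin{equation}\label{sep}
 \lambda^{-4}\|\Delta v\|+\lambda^2\|Vv\|\le C(\|\sh v\|+\lambda^{-1}\|v\|)\le C\Theta(v).
\end{equation}
Let $e^2=\|\sh v\|^2+\|v\|^2$. From $\ang{\sh v,v}\le e^2$ and H\"older's inequality we get $\|\nabla v\|\le\lambda^2e$ and $\|V^tv\|\le\lambda^{-2t}e$ for $0\le t\le 1/2$. Moreover
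\[ |\nabla_xV|\le CV^{1/2},\qquad |\nabla_wV|\le CV^{3/4},\qquad |\nabla\Phi|\le CV^{1/4}.\]
The terms of $\ang{[\Delta+\tau^2V,\mathcal D_\tau]v,v}$ that come from $A_\tau$ and $A_\tau^*$ are therefore bounded by
\[ C\kappa^2(|\tau|\,\|v\|\,\|\nabla v\|+\tau^2\|V^{1/2}v\|\,\|v\|)\le C\kappa^2\lambda^5e^2,\]
and those that come from $B(\tau\Phi)$ are bounded by
\[ C(|\tau|\,\|V^{1/4}v\|\,\|\nabla v\|+\tau^2\|V^{3/8}v\|^2)\le C\lambda^{9/2}e^2.\]
Thus $|\ang{[\sh,\sd]v,v}|\le C\kappa^2e^2$. Expanding $\|(\sh+i\epsilon\sd)v\|^2$ we find
\begin{equation}\label{basic}
 \Theta(v)\le C(\|\ell v\|+\kappa\|\sw v\|+\kappa\|v\|).
\end{equation}

\vskip 4pt
{\em Step 2. A lower bound for $\ell$.}
Identify $\TT^{d+2}$ with the cube $[-\pi,\pi]^{d+2}$. Let
\[ J=J_\tau\;\colon\;L^2(\TT^{d+2})\to L^2(\RR^{d+2})\]
be the isometry that extends a function by zero and passes to the variables $y=|\tau|^{1/2}x$, $z=\lambda(w_1+iw_2)$. Fix a cutoff $0\le\chi\le 1$, supported in the open cube and equal to $1$ near the origin. Put $\tilde v=J(\chi v)$. On the cube, the functions
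\[ 1-\chi,\qquad |\nabla\chi|,\qquad |\sin x_j-x_j|,\qquad |\Phi-(w_1+iw_2)^2|\]
are all at most $CV$. By (\ref{sep}) it follows that
\begin{equation}\label{model}
 \lambda^2\|(1-\chi)v\|+\|B_\pm\tilde v\|+\lambda^{1/2}\|A_\pm\tilde v'\|\le C\Theta(v).
\end{equation}
On the cube we also have $C^{-1}|w|^2\le W\le|w|^2$. On the finite dimensional space $\Ker B_\pm$ the norms $\|f\|$, $\||z|f\|$ and $\||z|^2f\|$ are equivalent. Splitting $\tilde v$ by means of $\Pi_B$, and using (\ref{Bgap}) and (\ref{model}), we obtain
\[ \|\sw v\|\le C(\Theta(v)+\|v\|),\qquad \|v\|\le C(\Theta(v)+\ang{\sw v,v}^{1/2}).\]
The first inequality turns (\ref{basic}) into $\Theta(v)\le C(\|\ell v\|+\kappa\|v\|)$. Insert this in the second, together with $\kappa\ang{\sw v,v}\le{\rm Re}\ang{\ell v,v}$. The result is $\kappa\|v\|\le C\|\ell v\|$. Hence
\begin{equation}\label{lower}
 \Theta(v)+\kappa\|\sw v\|\le C\|\ell v\|.
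\end{equation}

\vskip 4pt
{\em Step 3. An approximate idempotent.}
For every $\tau\ne 0$ the operator $\ell$ is elliptic of index zero, with positive real part. So it is invertible, and
\[ K_\tau=\kappa\,\sw E\,\ell^{-1}\]
is compact. Set $K_0=0$.

Let $\mathcal N=\Ker A_\pm\otimes\Ker B_\pm$, regarded as a subspace of the range of $E$ in $L^2(\RR^{d+2})$. Let $\Pi$ be the orthogonal projection onto $\mathcal N$, and $Q$ the idempotent with range $|z|^2\mathcal N$ and null space $\mathcal N^\perp$. It is the tensor product of an orthogonal projection with an operator that does not depend on $A$, so $\|Q\|\le C$. We claim that
\begin{equation}\label{idem}
 \|K_\tau-J^*QJ\|\le C\kappa.
\end{equation}
Let $f$ be smooth with $\|f\|=1$. Put $v=\ell^{-1}f$ and $g=JK_\tau f$. By (\ref{lower}), $\Theta(v)\le C$ and $\|g\|\le C$. By (\ref{Bgap}), (\ref{model}) and the gap of $A_\pm$,
\[ \|(1+|z|^2)(E\tilde v-\Pi\tilde v)\|\le C(1+C_A\lambda^{-1/2})\le 2C.\]
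In the variable $z$ the function $\sw$ is bounded by $|z|^2$ and converges to it pointwise. Since $\mathcal N$ is finite dimensional and $\kappa\|v\|\le C$, we conclude that $\|g-\kappa|z|^2\Pi\tilde v\|\le C\kappa$. In particular $\|g-Qg\|\le C\kappa$.

For $\varphi\in\mathcal N$ put $\varphi_\tau=\chi J^*\varphi$. Since $\varphi$ is a Schwartz function, $J\varphi_\tau\to\varphi$, and Taylor expansion gives $\|\sh\varphi_\tau\|=O(\lambda^{-1})$ and $\|\sd\varphi_\tau\|=O(\lambda^{-2})$. Therefore
\[ \ang{f-K_\tau f,\varphi_\tau}=\ang{v,(\sh-i\epsilon\sd)\varphi_\tau}\to 0,\]
uniformly in $f$. This means that $Q(Jf-g)\to 0$. So $\|g-QJf\|\le C\kappa$, which proves (\ref{idem}).

\vskip 4pt
{\em Step 4. Conclusion.}
Factor $Q=XY$ through $\CC^{r_\pm}$ with $YX=1$, where $r_\pm=\nu\dim\Ker A_\pm$. Put $X_\tau=J_\tau^*X$ and $Y_\tau=YJ_\tau$. The projections $J_\tau J_\tau^*$ tend strongly to $1$, and so do the dilations by which $J_{\tau+1}$ differs from $J_\tau$. By (\ref{idem}), Proposition \ref{propShift} applies when $\kappa$ is small. Thus
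\[ P=TL,\qquad T=1+(e^{i\theta}-1)K,\]
where $T$ is Fredholm on $L^2(\TT^{d+3})$, of index $r_--r_+$.

Constants may now depend on $\kappa$ and $A$. Use (\ref{sep}) and (\ref{lower}) for large $|\tau|$, and ellipticity for the other modes. This gives $\|u\|_{4/3}\le C(\|Lu\|+\|u\|)$. Since $T$ is Fredholm we have $\|f\|\le C(\|Tf\|+\|f\|_{-2})$. With $f=Lu$,
\[ \|u\|_{4/3}\le C(\|Pu\|+\|u\|).\]
Up to terms of order one, $P^*$ equals $L^*+\kappa(e^{-i\theta}-1)EWD_\theta^2$, to which the same argument applies. So $P$ is subelliptic with loss $2/3$.

The closure of $L$ is invertible on the sum of the modes $\tau\ne 0$, and is $\Delta$ on the mode $\tau=0$. It is therefore Fredholm of index zero, and $TL$ has index $r_--r_+$. By hypoellipticity the kernel and cokernel of $TL$ are $\Ker P$ and $\Ker P^*$.

\QED

\section{Counter Machines as Linear Systems}

A {\em two-counter machine} is a finite list of instructions, labeled $1,2,\ldots$, that act on two nonnegative integers. Each instruction is of one of two types.
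\begin{itemize}
\item {\em Increment.} Add $1$ to counter $j$ and go to a specified label.
\item {\em Test.} If counter $j$ is zero, go to a specified label. Otherwise subtract $1$ from it and go to another specified label.
\end{itemize}
On input $m$ the machine starts at label $1$ with counters $(m,0)$. It halts if it reaches the special label $0$. We use Minsky's theorem ([Mi], Chapter 14): {\em for each recursively enumerable set $S$ there is a two-counter machine that halts on input $2^j$ if and only if $j\in S$.}

Let $a_j=(y_j+\partial_{y_j})/\sqrt 2$. The Hermite functions $e_\mu$, $\mu\in\mathbb{N}^d$, are an orthonormal basis of $L^2(\RR^d)$. The operator $a_j$ lowers $\mu_j$ by one and multiplies by $\sqrt{\mu_j}$. We store the counters in $\mu_1$ and $\mu_2$. An {\em affine system} is an operator $R=R_1+R_0$, where $R_1$ is a linear system and $R_0$ a constant matrix.

\begin{proposition}\label{propMachine}
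For every two-counter machine and every $d\ge 2$ there is a pencil $R(t)=R'+tR''$ of affine systems on $\RR^d$ with the following properties. The entries of $R',R''$ are rational linear combinations of $1,a_j,a_j^*$. For every integer $m\ge 1$ the system $R(1/m)$ has a gap. Its kernel is zero if the machine halts on input $m$, and one dimensional otherwise.
\end{proposition}
As in Feynman's and Kitaev's history states, the solution will be a superposition of all stages of the computation. Here the stages are damped geometrically, so that an infinite computation is square integrable.

\vskip 6pt
\noindent{\bf Proof.}
The unknown functions are $s$, $s'$, and a pair $(p_k,g_k)$ for each instruction $k$. An increment has one {\em exit}, namely $p_k$. A test has two exits, $p_k$ for the zero branch and $g_k$ for the other branch. For each label $k\ge 0$ put
\[ f_k=\delta_{k1}s+\varepsilon\sum(\text{exits that lead to }k),\]
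where $\varepsilon>0$ is a small rational number. The components of $R(t)$ are the following expressions, in which $j$ denotes the counter on which instruction $k$ acts.
\[
\begin{array}{ll}
\text{Start:}& s'-a_1s,\qquad s-ta_1^*s',\qquad a_2s,\ \ldots,\ a_ds.\\[2pt]
\text{Increment }k\text{:}& p_k+a_j^*g_k,\qquad a_jp_k-f_k.\\[2pt]
\text{Test }k\text{:}& p_k+a_j^*g_k-f_k,\qquad a_jp_k.\\[2pt]
\text{Halt:}& f_0.
\end{array}
\]

Let $t=1/m$ and $e=e_{(m,0,\ldots,0)}$. The start expressions vanish for $(s,s')=(e,a_1e)$. If $s\perp e$ they control $\|s\|+\|s'\|$. To see this, call the first two $\rho$ and $\rho'$, so that
\[ (1-ta_1^*a_1)s=\rho'+ta_1^*\rho.\]
For $\mu_1\ne m$ we have $|1-t\mu_1|\ge c_m(1+\mu_1)$. So $\rho,\rho'$ control $(1+a_1^*a_1)^{1/2}s$ on these levels. The level $\mu_1=m$ is controlled by $a_2s,\ldots,a_ds$.

Next consider the equations $p+a_j^*g=f$, $a_jp=f'$. Write superscripts for the level $\mu_j$. The unique solution is
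\[ p^0=f^0,\qquad p^l=f'^{\,l-1}/\sqrt l,\qquad g^{l-1}=(f^l-p^l)/\sqrt l\qquad(l\ge 1),\]
and the solution operator has norm at most $2$. Let $u$ be the vector of all $(p_k,g_k)$. The expressions for the instructions take the form
\[ (\mathcal E-\varepsilon\Gamma)u-\iota s,\]
where $\Gamma,\iota$ are constant matrices and $\|\mathcal E^{-1}\|\le 2$. Choose $\varepsilon\|\Gamma\|\le 1/4$. Then $\mathcal E-\varepsilon\Gamma$ is bounded below, and for $s=e$ the instruction expressions vanish on
\[ u=\sum_{l\ge 0}(\varepsilon\mathcal E^{-1}\Gamma)^l\mathcal E^{-1}\iota e.\]
The $l$-th term has norm at most $2^{1-l}$ and Hermite degree at most $m+l+1$. So $v_m=(e,a_1e,u)$ is a Schwartz function. We have shown that, for all $v\in\mathcal S$,
\begin{equation}\label{line}
 \dist(v,\CC v_m)\le C_m\|R(1/m)v\|.
\end{equation}

The solution formula shows what an instruction does to an input $f_k=e_\mu$. Exactly one exit is nonzero, namely the one that the machine takes. It is a positive multiple of the basis vector given by the new counters. By induction, the $l$-th term of the series is located at the instruction executed at time $l$. Hence $f_0(v_m)=0$ if and only if the machine never halts. In that case (\ref{line}) is the required gap. If the machine halts, then $f_0$ is a bounded operator that does not vanish on $v_m$, and (\ref{line}) implies that $R(1/m)$ is bounded below.

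\QED

Theorem \ref{thmIndex} does not allow constant terms, which would correspond to $|D_\theta|^{1/2}$. We remove them with two more variables. Define the {\em double} of an affine system $R$ by
\[ \hat R(f,g)=(R_1f+R_0g,\;R_1g+R_0f).\]
It is unitarily equivalent to $(R_1+R_0)\oplus(R_1-R_0)$, and the reflection $y\mapsto -y$ conjugates $R_1-R_0$ to $-R$. So if $R$ has a gap then $\hat R$ has a gap, and $\dim\Ker\hat R=2\dim\Ker R$.

\begin{proposition}\label{propHom}
Let $R$ be an affine system on $\RR^d$ with a gap, and let $b_1,b_2$ be the annihilation operators in two additional variables. Let $A$ be the linear system on $\RR^{d+2}$ that sends $(v_0,v_1,v_2)$ to
\begin{align*}
&b_1v_0,\qquad b_2v_0,\qquad b_2v_1,\qquad b_1v_2,\qquad b_2^*v_1-b_1^*v_2,\\
&R_1v_0+R_0b_1v_1,\qquad R_1v_1+R_0b_1^*v_0.
\end{align*}
Then $A_+$ and $A_-$ have a gap, $\dim\Ker A_+=2\dim\Ker R$, and $\Ker A_-=0$.
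\end{proposition}
{\bf Proof.}
Expand $v_i=\sum v_i^{jk}e_{jk}$ in Hermite functions of the new variables. The first four expressions control all terms except $v_0^{00}$, $v_1^{j0}$ and $v_2^{0k}$. They also control the contribution of those terms to the fifth expression, because $\|b^*u\|\le\sqrt2\|bu\|$ if $u$ is orthogonal to $\Ker b$. So the first five expressions control
\[ \sum_jv_1^{j0}e_{j1}-\sum_kv_2^{0k}e_{1k}.\]
The two sums have only $e_{11}$ in common. With $f=v_0^{00}$ and $g=v_1^{10}$ it follows that
\[ \|v-(fe_{00},\,ge_{10},\,ge_{01})\|\le C\|Av\|.\]
The coefficient of $e_{00}$ in the sixth expression and that of $e_{10}$ in the seventh are the components of $\hat R(f,g)$. Hence $\|\hat R(f,g)\|\le\|Av\|$. Conversely, $A$ annihilates $(fe_{00},ge_{10},ge_{01})$ if $\hat R(f,g)=0$. This proves the statements about $A_+$.

In $A_-$ each $b_j$ is replaced by $-b_j^*$. As $\|b_j^*u\|\ge\|u\|$, the first four expressions show that $A_-$ is bounded below.

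\QED

\section{Proof of the Unsolvability Theorem}\label{secProof}

{\bf Proof of Theorem \ref{thmMain}.}
Choose a machine for $S$ by Minsky's theorem. Propositions \ref{propMachine} and \ref{propHom} give a pencil $A(t)$ of linear systems on $\RR^d$, with $d=n-3\ge 4$. Fix a rational $\kappa\in(0,\kappa_0]$. Multiply $A(t)$ by a small rational multiple of $\sqrt2$, so that $\alpha_j,\beta_j$ are rational pencils of norm at most $\kappa^2$ for $0\le t\le 1$. Then (\ref{defP}) defines a pencil $P(t)$ of rational second order operators on $\TT^n$. By Theorem \ref{thmIndex}, $P=P(1/m)$ is subelliptic with loss $2/3$. Its index is $0$ if the machine halts on input $m$, and $-2\nu$ otherwise.

It remains to reduce the order. We have $P=\Delta+FD_\theta$, where $F$ is of first order. Let $\mathcal C$ be a constant coefficient Dirac operator in $(x,w)$, with $\mathcal C^2=\Delta$ and Clifford matrices over $\ZZ[i]$ of size $\rho$. On the tensor product of the two fibers, taken twice, put
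\[ P'=\begin{pmatrix}F&\mathcal C\\ \mathcal C&-D_\theta\end{pmatrix},\qquad
\mathcal C'=\begin{pmatrix}D_\theta&\mathcal C\\ \mathcal C&-D_\theta\end{pmatrix},\qquad
P'\mathcal C'=\begin{pmatrix}P&Z\\0&\Delta+D_\theta^2\end{pmatrix},\]
where $Z$ is of order two. The operator $\mathcal C'$ is elliptic and self-adjoint, and its kernel consists of the constants.

The product $P'\mathcal C'$ is subelliptic with loss $2/3$. For the operator itself, the second row controls the second component in $H^2$, and then the first row controls the first component in $H^{4/3}$. For the adjoint, $P^*$ controls the first component in $H^{4/3}$, and then ellipticity of $\Delta+D_\theta^2$ controls the second in $H^{4/3}$.

Writing $u=\mathcal C'u'+{\rm const}$, we deduce $\|u\|_{1/3}\le C(\|P'u\|+\|u\|)$. The same estimate for $P'^*$ is Proposition \ref{propFred} with $s=-1$, applied to $\mathcal C'P'^*$. The index on $C^\infty$ is additive, so $\Index P'=\rho\Index P$. Finally, $P'$ has the form $P_0+tP_1$, and for $t=1/m$ we have $mP'=P_1+mP_0$.

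\QED

The information that an algorithm lacks can be identified exactly. It is the constant in the subelliptic estimate.

\begin{proposition}\label{propConst}
There is an algorithm that computes the index of a rational first order operator $P$ from its coefficients and from rational numbers $\delta<1$ and $C$ for which (\ref{sub}) holds for $P$ and $P^*$.
\end{proposition}
{\bf Proof.}
Let $\chi_R$ be the Fourier multiplier that is $1$ for $|\xi|\le R$, zero for $|\xi|\ge 2R$, and linear in $|\xi|$ in between. For $R$ above a computable bound, $[P,\chi_R]$ has computably bounded norm and vanishes on frequencies $|\xi|<R/2$. By (\ref{sub}),
\[ \|u-\chi_Ru\|+\|[P,\chi_R]u\|\le C'R^{\delta-1}(\|Pu\|+\|u\|),\]
with $C'$ computable. By the min-max principle, each singular value $\mu_j(P)$ is approximated, with a computable error bound, by the corresponding singular value of $P$ on frequencies $|\xi|\le 2R$. The same holds for $P^*$. Search for a rational $c>0$ and integers $j,j'$ with
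\[ \mu_j(P)<c<\mu_{j+1}(P),\qquad \mu_{j'}(P^*)<c<\mu_{j'+1}(P^*).\]
The search ends, since the singular values tend to infinity. The nonzero singular values of $P$ and $P^*$ agree, so the index is $j-j'$.

\QED

\noindent{\bf Remark.}
If $S$ is undecidable, it follows that the best constants in (\ref{sub}) for $P_1+mP_0$ and its adjoint are not bounded by any computable function of $m$. On the other hand, if (\ref{sub}) fails for given $\delta$ and $C$, a search through trigonometric polynomials will detect it. So an oracle for the halting problem can find valid constants. The index problem for rational first order subelliptic operators is therefore Turing equivalent to the halting problem.

\section{The Threshold $2/3$}\label{secSharp}

Theorem \ref{thmSharp} rests on the following property of linear systems. The {\em degree} of a finite linear combination of Hermite functions $e_\mu$ is the largest $|\mu|$ that occurs.

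\begin{proposition}\label{propParity}
Let $B=\sum_j(C_ja_j+C_j^*a_j^*)$, where the $C_j$ are $r\times r$ matrices, $r\ge 1$, act on $L^2(\RR^n,\CC^r)$. Let $0\le\alpha<1$. There is no $c>0$ such that, for all large $R$,
\begin{equation}\label{nogap}
 \|Bv\|\ge cR^{-\alpha}\|v\|\qquad\text{whenever }\deg v\le R^2.
\end{equation}
\end{proposition}
The idea is that $B$ anticommutes with the parity operator $v(y)\mapsto v(-y)$, whose regularized trace is $2^{-n}r\ne 0$. The regularization is the familiar expression of the Weyl symbol at the origin as a trace against parity [Ro]. We carry it out with coherent states.

\vskip 6pt
\noindent{\bf Proof.}
Finite Hermite sums are analytic vectors for $B$, so $B$ is essentially self-adjoint. Assume (\ref{nogap}). Choose $\alpha<\beta<1$, and put
\[ \eta=R^{-\beta},\qquad X_k=(1+iB/\eta)^{-k},\qquad k=0,1,2,\ldots\]
For $z\in\CC^n$ let $\phi_z=\exp(-|z|^2/2+\sum z_ja_j^*)\,e_0$. It is a unit vector with $a_j\phi_z=z_j\phi_z$. Let $F_k(z)$ be the $r\times r$ matrix $\ang{X_k\phi_z,\phi_{-z}}$. We will evaluate $\int\tr F_k$ in two ways. Constants are independent of $R$ and $z$.

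{\em Decay.} For $z\ne 0$ let $\Lambda=|z|^{-1}\sum(\bar z_ja_j+z_ja_j^*)$. In the state $\phi_{\pm z}$, this operator has the normal distribution with mean $\pm 2|z|$ and variance $1$. Also $e^{is\Lambda}Be^{-is\Lambda}=B+sH$, where $H$ is a Hermitian matrix of bounded norm. So the $j$-th derivative of $X(s)=e^{is\Lambda}X_ke^{-is\Lambda}$ has norm $O(\eta^{-j})$. Differentiate the identity
\[ e^{-4is|z|}F_k(z)=\ang{X(s)e^{is(\Lambda-2|z|)}\phi_z,\;e^{is(\Lambda+2|z|)}\phi_{-z}}\]
$l$ times at $s=0$. We obtain, for every $l$,
\begin{equation}\label{decay}
 |F_k(z)|\le C_{k,l}\,(\eta|z|)^{-l}.
\end{equation}

{\em Conservation.} Differentiation of $\phi_{\pm z}$ gives
\[ \partial_{\bar z_j}F_k=-\ang{(a_jX_k+X_ka_j)\phi_z,\phi_{-z}},\qquad
\partial_{z_j}F_k=\ang{(a_j^*X_k+X_ka_j^*)\phi_z,\phi_{-z}},\]
where an operator to the left of $X_k$ acts on $\phi_{-z}$ by its adjoint. Since $BX_k+X_kB=-2i\eta(X_{k-1}-X_k)$, it follows that
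\[ -2i\eta\,\tr(F_{k-1}-F_k)=\sum_j\left(\partial_{z_j}\tr(C_j^*F_k)-\partial_{\bar z_j}\tr(C_jF_k)\right).\]
By (\ref{decay}) the right hand side has integral zero. So for every $k$ and $R$,
\begin{equation}\label{cons}
 \int_{\CC^n}\tr F_k=\int_{\CC^n}\tr F_0=r\int_{\CC^n}e^{-2|z|^2}=r(\pi/2)^n.
\end{equation}

{\em Smallness.} Fix $k$ with $(\beta-\alpha)k>2n$. For $0\le j\le k$ let $\pi_j$ be the projection onto degrees at most $R_j=(k+j)R^2/2k$. For $j<k$ let $\chi_j$ be the function of the degree that is $1$ up to $R_j$, zero from $R_{j+1}-1$ on, and linear in between. As $B$ changes the degree by one, $[B,\chi_j]=[B,\chi_j]\pi_{j+1}$, and this operator has norm $O(R^{-1})$. Apply (\ref{nogap}) to $\chi_ju$. Since $R^{-1}\le\eta$,
\[ \|\pi_ju\|\le CR^\alpha(\|\pi_{j+1}Bu\|+\eta\|\pi_{j+1}u\|).\]
Iterate this $k$ times and use $\|B^jX_k\|\le\eta^j$ for $j\le k$. We find $\|\pi_0X_k\|\le CR^{(\alpha-\beta)k}$.

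The degree of $\phi_{-z}$ has the Poisson distribution with mean $|z|^2$. So for $|z|\le R/2$ the norm of $(1-\pi_0)\phi_{-z}$ is exponentially small in $R^2$, and $|F_k(z)|\le CR^{(\alpha-\beta)k}$. For $|z|\ge R/2$ we use (\ref{decay}), with $(1-\beta)l>2n$. Together,
\[ \int_{\CC^n}|F_k|\le CR^{2n}\left(R^{(\alpha-\beta)k}+R^{(\beta-1)l}\right).\]
This tends to zero as $R\to\infty$, in contradiction with (\ref{cons}).

\QED

\noindent{\bf Proof of Theorem \ref{thmSharp}.}
We use H\"ormander's method of localizing a subelliptic estimate [H\"o1]. We may assume $1/2\le\delta<2/3$. Replacing $P$ by $\left(\begin{smallmatrix}0&P^*\\P&0\end{smallmatrix}\right)$, we may also assume that $P$ is formally self-adjoint. Suppose that $P$ is not elliptic. Choose coordinates and an orthonormal frame in which the Hermitian principal symbol $\sigma(x,\xi)$ is singular at $(0,\xi_0)$, with $\xi_0\ne 0$. Put
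\[ \sigma_0=\sigma(0,\xi_0),\qquad B'=\sum_j\left(\partial_{x_j}\sigma(0,\xi_0)\,y_j+\partial_{\xi_j}\sigma(0,\xi_0)\,D_{y_j}\right).\]
Let $R\ge 1$, let $hR^2$ be small, and let $v$ have degree at most $R^2+1$. We test (\ref{sub}) on
\[ u(x)=\chi(x)\,e^{ix\cdot\xi_0/h}\,h^{-n/4}v(h^{-1/2}x),\]
where $\chi$ is a cutoff equal to $1$ near $0$. Under this substitution $x$ becomes $h^{1/2}y$, and $hD_x$ becomes $\xi_0+h^{1/2}D_y$. A product of $l$ operators $y_j,D_{y_j}$ applied to $v$ has norm $O(R^l)\|v\|$. So the Fourier transform of $u$ is concentrated near $\xi_0/h$, and
\[ h^{k-\delta}\|u\|_{k-\delta}\ge c\|v\|,\qquad h^{k-1}\|u\|_{k-1}\le C\|v\|.\]
Taylor expansion of the coefficients of $h^kP$ now turns (\ref{sub}) into
\[ ch^\delta\|v\|\le\|(\sigma_0+h^{1/2}B')v\|+ChR^2\|v\|.\]

Let $\pi$ be the orthogonal projection onto $\Ker\sigma_0\ne 0$. Let $\sigma_0^+$ be the inverse of $\sigma_0$ on the orthogonal complement, extended by zero. For $v_0$ of degree at most $R^2$ with values in $\Ker\sigma_0$, take $v=v_0-h^{1/2}\sigma_0^+B'v_0$. Then $\|v_0\|\le\|v\|\le C\|v_0\|$, and
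\[ (\sigma_0+h^{1/2}B')v=h^{1/2}\pi B'v_0-hB'\sigma_0^+B'v_0.\]
Therefore
\[ ch^\delta\|v_0\|\le h^{1/2}\|\pi B'v_0\|+ChR^2\|v_0\|.\]
For large $R$ choose $h$ such that $ChR^2=ch^\delta/2$. Then $B=\pi B'\pi$, acting on functions with values in $\Ker\sigma_0$, satisfies (\ref{nogap}) with
\[ \alpha=\frac{2\delta-1}{1-\delta}.\]
Since $\delta<2/3$ we have $\alpha<1$, and this contradicts Proposition \ref{propParity}.

\QED

\noindent{\bf Remark.}
A Heisenberg elliptic differential operator of order one on a contact manifold would have loss $1/2$. By Theorem \ref{thmSharp} there is no such operator. For horizontal Dirac operators, the failure of hypoellipticity was shown by Hasselmann [Ha].

\section{Scalar Operators}\label{secScalar}

We now prove Theorem \ref{thmScalar}. The index is calculated as before. The loss is larger than one derivative, so hypoellipticity needs a separate argument. In this section constants may depend on $m$.

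\vskip 6pt
\noindent{\bf Proof of Theorem \ref{thmScalar}.}
{\em Step 1. A model with one unknown.}
Let $R=R(1/m)$ be the system of Proposition \ref{propMachine} on $\RR^2$, for a machine associated to $S$. Say that it has $p$ unknowns. We store the $2p$ unknowns of $\hat R$ in the lowest levels of a third variable, with annihilation operator $b$. For $0\le j<2p$ put
\[ Z_0=\prod_{0\le i<2p}(b^*b-i),\qquad F_j=b^j\prod_{0\le i<2p,\;i\ne j}(b^*b-i).\]
Expand a scalar function on $\RR^3$ as $v=\sum v^je_j$ in the third variable. Then $Z_0v$ controls the levels $j\ge 2p$. The coefficient of $e_0$ in $F_jv$ is a nonzero multiple of $v^j$, and there is no other term if $Z_0v=0$. Consider the components of
\[ \hat R\big((F_0v,F_2v,\ldots,F_{2p-2}v),\,(F_1v,F_3v,\ldots,F_{2p-1}v)\big).\]
Each is a noncommutative polynomial in $y_j,\partial_{y_j}$, applied to $v$, whose monomials are all of even length or all of odd length. Multiply the odd ones on the left by $a_1^*$, which is bounded below. Together with $Z_0$, we obtain scalar operators $Z_i$ with rational coefficients. Their monomials have even length at most $2k$, with $k$ independent of $m$. The system $Z^+=(Z_i)$ has a gap, and $\dim\Ker Z^+=2\dim\Ker R$.

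Let $Z^-$ be obtained by replacing $y$ with $-y$ in these polynomials, and multiplying each monomial of length $2l$ by $(-1)^l$. This changes $b^*b$ to $-bb^*$. Hence $Z_0^-$, and with it $Z^-$, is bounded below.

\vskip 4pt
{\em Step 2. The operator.}
For real $\tau\ne 0$ define $Z_{i,\tau}$ on $\TT^3$ as follows. In each monomial of length $2l$ replace $y_j$ by $\tau\sin x_j$ and $\partial_{y_j}$ by $\partial_{x_j}$, and multiply by $\tau^{-l}$. Let $Y_I$ denote the words of length $|I|$ in the nine letters
\[ |\tau|^{-1/2}D_{x_j},\qquad |\tau|^{1/2}\sin x_j,\qquad |\tau|^{1/2}(1-\cos x_j).\]
With $N=4k+4$ put
\[ \ell_\tau=\sum_iZ_{i,\tau}^*Z_{i,\tau}+\tau^{-1}+\tau^{-2}\sum_{|I|=N}Y_I^*Y_I.\]
Then $\tau^{N+2}\ell_\tau$ is a polynomial in $\tau$. Substituting $D_\theta$ for $\tau$ gives a formally self-adjoint rational operator $L$ on $\TT^4$. Define
\[ P=L+(e^{i\theta}-1)D_\theta^{N+1}.\]
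The operator $m^2P$ is a quadratic polynomial in $m$. The terms involving $Z_{i,\tau}$ have order at most $N+2+2k<2N$. So $P$ has order $2N$, and principal symbol
\[ \Big(|\xi|^2+\tau^2\sum_j(2-2\cos x_j)\Big)^N.\]
It is elliptic outside $\Sigma=\{x=0,\;\xi=0\}$.

\vskip 4pt
{\em Step 3. The index.}
Let $|\tau|$ be large, and consider the positive form
\[ q(v)=\sum_i\|Z_{i,\tau}v\|^2+|\tau|^{-1}\|v\|^2+\tau^{-2}\sum_{|I|=N}\|Y_Iv\|^2.\]
Put $M_l=\max_{|I|=l}\|Y_Iv\|$. The letters are symmetric, so $M_l^2\le M_{l-1}M_{l+1}$. Interpolation between $l=0$ and $l=N$ gives
\begin{equation}\label{words}
 M_l\le|\tau|^{3/4}q(v)^{1/2}\qquad\text{for }l\le 2k+2.
\end{equation}
Define $J$ as in Section \ref{secIndex}, by $y=|\tau|^{1/2}x$. Let $\chi$ be a cutoff equal to $1$ near $0$ and supported in $|x|<1$. On its support, $x_j-\sin x_j$ is a smooth multiple of $\sin^3x_j$. The function $1-\chi$ and the derivatives of $\chi$ are smooth multiples of $\sum(2-2\cos x_j)$, which is $|\tau|^{-1}$ times a sum of squares of letters. Consequently
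\[ \|(1-\chi)v\|+\|Z_i^\pm J(\chi v)-J(\chi Z_{i,\tau}v)\|\le C|\tau|^{-1}\sum_{l\le 2k+2}M_l.\]
By (\ref{words}) and the gap of $Z^\pm$,
\begin{equation}\label{near}
 \dist(Jv,\Ker Z^\pm)\le Cq(v)^{1/2}.
\end{equation}

For $\tau<0$ this says $\|v\|^2\le Cq(v)$, and so $\ang{\ell_\tau v,v}\ge q(v)/2$. For $\tau>0$ we have $\ang{\ell_\tau v,v}=q(v)$. In both cases $\ell_\tau$ is positive and invertible. Put $K_\tau=\tau^{-1}\ell_\tau^{-1}$. Then $K_\tau\to 0$ as $\tau\to-\infty$.

For $\tau>0$ we have $0\le K_\tau\le 1$. If $\|f\|=1$ and $v=K_\tau f$, then $q(v)\le\tau^{-1}$. By (\ref{near}), $Jv$ is within $O(\tau^{-1/2})$ of $\Ker Z^+$. For $\varphi\in\Ker Z^+$ and $\varphi_\tau=\chi J^*\varphi$ we have $\|Z_{i,\tau}\varphi_\tau\|=O(\tau^{-1})$ and $\|Y_I\varphi_\tau\|=O(1)$. The Cauchy-Schwarz inequality for the positive operator $\ell_\tau-\tau^{-1}$ gives
\[ \ang{f-v,\varphi_\tau}=\tau\ang{(\ell_\tau-\tau^{-1})v,\varphi_\tau}=O(\tau^{-1/2}).\]
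So $K_\tau-J^*\Pi J\to 0$ as $\tau\to+\infty$, where $\Pi$ is the projection onto $\Ker Z^+$.

Cut $K_\tau$ off smoothly to zero for bounded $\tau$. By Proposition \ref{propShift}, the operator $T=1+(e^{i\theta}-1)K$ is Fredholm of index $-\dim\Ker Z^+$. The closure of $L$ is self-adjoint and Fredholm. The differences $P-TL$ and $P^*-LT^*$ are bounded and involve only finitely many Fourier modes, so they are compact relative to $L$. Hence $P$ is Fredholm on the domain of $L$, with index $-2\dim\Ker R$. This is $\Index P$, once we know that $P$ and $P^*$ are hypoelliptic.

\vskip 4pt
{\em Step 4. Hypoellipticity.}
Each word $Y_I$ is a power of $|\tau|$ times a fixed operator. By (\ref{words}),
\[ \|(\partial_\tau^jZ_{i,\tau})v\|\le C_j|\tau|^{3/4-j}q(v)^{1/2}.\]
It follows that $\ell_\tau^{-1/2}(\partial_\tau^j\ell_\tau)\ell_\tau^{-1/2}$ has norm $O(|\tau|^{-1/4})$ for $j=1$, and $O(|\tau|^{3/2-j})$ for $j\ge 2$. Both are $O(|\tau|^{-j/4})$. Therefore
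\[ \|\partial_\tau^jK_\tau\|\le C_j|\tau|^{-j/4}.\]
Thus $K_\tau$ is a symbol of class $S^0_{1/4,0}$ on the circle, with values in the bounded operators on $L^2(\TT^3)$. For large $|\tau|$ it is close to a projection, so $1+(e^{i\theta}-1)K_\tau$ has a uniformly bounded inverse. The standard symbolic construction gives pseudolocal parametrices for $T$ and $T^*$, acting on $L^2(\TT^3)$-valued distributions in $\theta$. The symbol $\tau^{-N-1}K_\tau$ gives one for $L$.

Suppose that $Pu$ is smooth near a point $(0,\theta_0)$; at all other points $P$ is elliptic. Near this point the wave front set of $u$ lies in $\Sigma$. Multiply $u$ by cutoffs in $x$ and in $\theta$. We may then assume that ${\rm WF}(u)\subseteq\Sigma$, and that $Pu$ is smooth on $\TT^3\times I$ for an interval $I$ around $\theta_0$. Since $\tau\ne 0$ on $\Sigma$, the function $u$ and all its $x$-derivatives are $L^2(\TT^3)$-valued distributions in $\theta$. The parametrices for $T$ and $L$ show that $u\in C^\infty(I,L^2(\TT^3))$. So over $I$ the wave front set contains no covector with $\tau\ne 0$, and is therefore empty. The same argument applies to $P^*$, with the two parametrices in the opposite order.

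\QED

\section*{References}

\newcommand{\bib}[1]{\vskip 3pt\noindent\hangindent1em [#1]\ }

\bib{AMY} I.\ Androulidakis, O.\ Mohsen and R.\ Yuncken,
{\sl A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer-Nourrigat conjecture},
arXiv:2201.12060.

\bib{AS} M.\ F.\ Atiyah and I.\ M.\ Singer,
{\sl The index of elliptic operators III},
Ann.\ of Math.\ 87 (1968), 546--604.

\bib{BvE} P.\ Baum and E.\ van Erp,
{\sl $K$-homology and index theory on contact manifolds},
Acta Math.\ 213 (2014), 1--48.

\bib{Bo} L.\ Boutet de Monvel,
{\sl On the index of Toeplitz operators of several complex variables},
Invent.\ Math.\ 50 (1979), 249--272.

\bib{CJMM} U.\ Chabaud, M.\ Joseph, S.\ Mehraban and A.\ Motamedi,
{\sl Bosonic quantum computational complexity},
arXiv:2410.04274.

\bib{CPW} T.\ Cubitt, D.\ P\'erez-Garc\'{\i}a and M.\ Wolf,
{\sl Undecidability of the spectral gap},
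Nature 528 (2015), 207--211.

\bib{DL} J.\ Denef and L.\ Lipshitz,
{\sl Power series solutions of algebraic differential equations},
Math.\ Ann.\ 267 (1984), 213--238.

\bib{GK} M.\ Goffeng and A.\ Kuzmin,
{\sl Index theory of hypoelliptic operators on Carnot manifolds},
arXiv:2203.04717.

\bib{GvE} A.\ Gorokhovsky and E.\ van Erp,
{\sl The Heisenberg calculus, index theory and cyclic (co)homology},
arXiv:2010.02884.

\bib{Gr} V.\ V.\ Gru\v{s}in,
{\sl On a class of hypoelliptic operators},
Mat.\ Sb.\ 83 (1970), 456--473.

\bib{Ha} S.\ Hasselmann,
{\sl Spectral triples on Carnot manifolds},
arXiv:1404.5494.

\bib{H\"o1} L.\ H\"ormander,
{\sl Pseudo-differential operators and non-elliptic boundary problems},
Ann.\ of Math.\ 83 (1966), 129--209.

\bib{H\"o2} L.\ H\"ormander,
{\sl On the index of pseudodifferential operators},
Elliptische Differentialgleichungen, Band II, 127--146, Akademie-Verlag, Berlin, 1971.

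\bib{H\"o3} L.\ H\"ormander,
{\sl The Analysis of Linear Partial Differential Operators IV},
Springer, 1985.

\bib{JR} R.\ Jackiw and P.\ Rossi,
{\sl Zero modes of the vortex-fermion system},
Nuclear Phys.\ B 190 (1981), 681--691.

\bib{Mi} M.\ Minsky,
{\sl Computation: Finite and Infinite Machines},
Prentice-Hall, 1967.

\bib{Mo1} O.\ Mohsen,
{\sl Index theorem for inhomogeneous hypoelliptic differential operators},
arXiv:2001.00488.

\bib{Mo2} O.\ Mohsen,
{\sl On the index of maximally hypoelliptic differential operators},
arXiv:2201.13049.

\bib{Ro} A.\ Royer,
{\sl Wigner function as the expectation value of a parity operator},
Phys.\ Rev.\ A 15 (1977), 449--450.

\bib{Ta} Y.\ Tachikawa,
{\sl Undecidable problems in quantum field theory},
arXiv:2203.16689.

\bib{vE1} E.\ van Erp,
{\sl The Atiyah-Singer index formula for subelliptic operators on contact manifolds, Part I},
Ann.\ of Math.\ 171 (2010), 1647--1681.

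\bib{vE2} E.\ van Erp,
{\sl The Atiyah-Singer index formula for subelliptic operators on contact manifolds, Part II},
Ann.\ of Math.\ 171 (2010), 1683--1706.

\bib{vE3} E.\ van Erp,
{\sl The index of hypoelliptic operators on foliated manifolds},
J.\ Noncommut.\ Geom.\ 5 (2011), 107--124.

\end{document}
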